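\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Periodic points and Galois groups of difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\At}{\operatorname{At}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\section{Introduction} \label{sec:intro}

Let $f$ be a dominant self map of a complex variety $X$ and let $A$ be an
invertible matrix of rational functions on $X$. If the difference equation
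$B\circ f = AB$ has an invertible rational solution $B$, then the products
\[
A_n(x) = A(f^{n-1}(x))\cdots A(f(x))A(x), \qquad f^n(x) = x,
\]
are the identity for all periodic orbits missing a proper subvariety. We
call these products the \emph{monodromies} of the equation. They play the
role of the $p$-curvatures in the conjecture of Grothendieck and Katz
\cite{katz}, and the same two problems arise. Are they the only obstruction
to a rational solution? Do they determine the Galois group?

For $f(x)=qx$ one uses the periodic orbits of the reductions of $f$; the
resulting conjecture of B\'ezivin was proved by Di Vizio \cite{divizio}, and
extended by Di Vizio and Hardouin \cite{dvh}. For $f(x)=x+1$ the analogous
statement is false, as $A = 1+1/(2x)$ shows (see \cite{vdps}). Over a
hyperbolic system, the theorems of Liv\v{s}ic \cite{livsic} and Kalinin
\cite{kalinin} produce a H\"older solution from trivial monodromies, but
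they do not address its rationality. For finite coverings of hyperbolic flows there is the
Chebotarev theorem of Parry and Pollicott \cite{pp}. The density theorems
of Etingof \cite{etingof} and Poulet \cite{poulet}, for $q$-difference and
Mahler equations, describe the Galois group by connection matrices rather
than by periodic orbits.

We shall solve both problems for all polarised self maps of complex
projective varieties, in a strong form: the monodromies are Zariski dense
in the Galois group (Theorem \ref{thm:main}). There is no restriction on the
dimension, the rank or the singularities of the equation. We know of no
published result of this kind for such maps in dimension greater than one,
nor of the density statement even for Mahler equations in one variable.

Section \ref{sec:1} contains the statement and its consequences. In Section
\ref{sec:2} we prove that a local analytic section which is invariant under
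the inverse branches of $f$ is rational (Proposition \ref{prop:rational}).
This rests on a zero estimate and Siegel's method of counting sections; a
theorem in the same spirit for local conjugacies in one variable is due to
Inou \cite{inou}. In Section \ref{sec:3} we interpolate, in the manner of
Skolem, the periodic orbits which spend a long time near a repelling cycle.
Such orbits were used by Eremenko and van Strien \cite{evs} and by Ji and
Xie \cite{jixie} to study multipliers on $\bP^1$. The interpolation gives
vector fields, and in Section \ref{sec:4} we show that these span an
algebraic foliation, from which the theorem follows.

\section{} \label{sec:1}

Throughout, $X$ is an irreducible complex projective variety of dimension
$d \geq 1$, $f:X\to X$ is a morphism and $L$ is a very ample line bundle
with $f^*L\cong L^{\otimes q}$, $q>1$. The degree of $f$ is $\delta=q^d$. We
fix $A\in \GL_r(\C(X))$. The letter $Z$ denotes a proper closed subset of
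$X$, outside which $X$ is smooth, $f$ is \'etale and $A$ is a morphism to
$\GL_r$. We shall enlarge $Z$ when convenient.

We recall the Galois group in geometric form (cf.~\cite{vdps}). Put
\[
F(x,e) = (f(x),A(x)e), \qquad (x,e)\in X\times \GL_r .
\]
This rational map commutes with right multiplication by $\GL_r$. Let $E$ be
minimal among the nonempty closed subsets of $X\times \GL_r$ which are
mapped into themselves by $F$ and all of whose components dominate $X$. The
\emph{Galois group} is $G=\{g \in \GL_r \mid Eg=E\}$.

\begin{lem} \label{lem:torsor}
If $Z$ is large enough, $E$ is a principal $G$-bundle over $X-Z$. Any
$F$-invariant morphism from $E|_{X-Z}$ to a variety is constant.
\end{lem}

\begin{proof}
The points $x$ whose orbit is Zariski dense and avoids $Z$ form a Zariski
dense set, since they have full measure for the measure $\mu$ of Section
\ref{sec:2}. Let $x$ be such a point and $e\in E_x$. In the Zariski closure
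of the orbit of $(x,e)$, the union of the components dominating $X$ is
nonempty and invariant. By minimality the orbit is dense in $E$, which
proves the second assertion. If also $eg\in E_x$, comparing the two orbits
gives $Eg=E$. So $E_x=eG$ for a dense set of $x$, and hence, by
constructibility, for $x$ in a dense open set.
\end{proof}

From now on $Z$ is as in the lemma. If $f^n(x)=x$, the orbit of $x$ avoids
$Z$ and $e\in E_x$, then $e^{-1}A_n(x)e$ lies in $G$. As $e$ varies we get a
conjugacy class of $G$.

\begin{thm} \label{thm:main}
For any $Z$, the elements $e^{-1}A_n(x)e$ form a Zariski dense subset of
$G$. Here $n$ runs over the positive integers, $x$ over the fixed points of
$f^n$ whose orbit avoids $Z$, and $e$ over $E_x$.
\end{thm}

\begin{rem}
For trivial $G$ this says that the periodic points are Zariski dense, which
is known over any algebraically closed field \cite[Theorem 5.1]{fak}.
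\end{rem}

\begin{cor} \label{cor:groth}
The equation $B\circ f=AB$ has a solution $B\in\GL_r(\C(X))$ if and only if,
for some $Z$, one has $A_n(x)=1$ whenever $f^n(x)=x$ and the orbit of $x$
avoids $Z$. If all the data are defined over a number field, it suffices
that this condition hold for the $\overline{\mathbb{F}}_p$-points of the
reductions at infinitely many primes.
\end{cor}

\begin{proof}
The condition is clearly necessary. If it holds then $G$ is trivial, so $E$
is the graph of a solution. For the last assertion, $f^n$ has finitely many
fixed points (see the proof of \cite[Theorem 5.1]{fak}), so they are
algebraic. A periodic orbit which avoids $Z$ still does so modulo almost
every prime. Hence $A_n(x)-1$ vanishes modulo infinitely many primes, and so
is zero.
\end{proof}

Two matrices $A$ and $(B\circ f)^{-1}AB$, with $B\in\GL_r(\C(X))$, are
called equivalent.

\begin{cor}
Suppose that $A$ and $A'$ have the same size and that
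$\operatorname{tr}A_n(x)=\operatorname{tr}A'_n(x)$ whenever $f^n(x)=x$ and
the orbit of $x$ avoids $Z$. Then $A$ and $A'$ are equivalent to block
triangular matrices with the same diagonal blocks, up to order.
\end{cor}

\begin{proof}
Choose $E$ for $A\oplus A'$ inside $X\times\GL_r\times\GL_r$. By the theorem
the two resulting representations of $G$ have the same character, hence the
same composition factors. Their composition series give $F$-invariant
filtrations of the associated vector bundles, and we take rational frames
adapted to these.
\end{proof}

\begin{rem}
For the $q$-th power map of $\bP^d$, the theorem describes the Galois group
of a Mahler system $B(z_1^q,\ldots,z_d^q)=A(z)B(z)$ by the values of $A$ at
roots of unity of order prime to $q$. For $A=Df$, written in a rational
frame, it shows that the multipliers of the periodic orbits avoiding $Z$
can satisfy a nontrivial algebraic relation only if $f$ preserves a
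rational reduction of the frame bundle to a proper subgroup of $\GL_d$.
\end{rem}

\section{} \label{sec:2}

We shall use the following facts. Let $g$ be a dominant rational self map
of a smooth complex projective variety, whose topological degree $\delta$
exceeds its other dynamical degrees. Then there is an invariant probability
measure $\mu$ with these properties.
\begin{enumerate}
\item[(a)] For every smooth probability measure $\Theta$,
$\delta^{-n}(g^n)^*\Theta\to\mu$. Also $g^*\mu=\delta\mu$, and $\mu$ is
mixing \cite{guedj, ds}.
\item[(b)] Quasi-plurisubharmonic functions are $\mu$-integrable, and $\mu$
gives no mass to locally pluripolar sets \cite{guedj, ds}.
\item[(c)] The Lyapunov exponents of $\mu$ are positive
\cite{guedj, dethelin}. Let $\hat\mu$ be the natural extension of $\mu$ to
the space of backward orbits $\hat x=(x_0,x_{-1},\ldots)$. For almost every
$\hat x$ there are $\rho,c,\epsilon>0$ such that, for all $n$, the local
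inverse of $g^n$ sending $x_0$ to $x_{-n}$ is defined on the ball of radius
$\rho$ about $x_0$ and has Lipschitz constant at most $ce^{-\epsilon n}$
\cite{bd, dd}.
\end{enumerate}
The dynamical degrees of $f$ are $1,q,\ldots,q^d$, so this applies to $f$ on
a resolution of $X$. By (b) we may regard $\mu$ as a measure on $X$. Let $J$
be its support. No nonempty open subset of $J$ lies in a proper analytic
subset of a ball.

A \emph{branch of order $n$} on a connected open set $D\subset X$ is a
holomorphic map $\phi:D\to X$ such that $f^n\circ\phi$ is the identity and
$f^j(\phi(D))\cap Z=\emptyset$ for $0\leq j\leq n$. Distinct branches of the
same order have disjoint images. By (a), $\mu(\phi(W))=\delta^{-n}\mu(W)$
for Borel sets $W\subset D$; in particular $\phi(J\cap D)\subset J$.

\begin{lem} \label{lem:branch}
Any open set $V$ meeting $J$ contains the closure of a coordinate ball $D$,
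centred at a point of $J$ and with closure disjoint from $Z$, with the
following property. For each open set $O$ meeting $J$ there is $c>0$ such
that, for all large $n$, at least $c\delta^n$ branches of order $n$ on $D$
have image in $O$.
\end{lem}

\begin{proof}
By (b) and the ergodic theorem, $n^{-1}\log\operatorname{dist}(x_{-n},Z)\to0$
for almost every $\hat x$. So, after decreasing $\rho$, the local inverses
in (c) are branches. Choose a set of positive $\hat\mu$-measure on which
$x_0\in V-Z$ and the constants in (c) are uniform. There is then a small
ball $D$, centred in $J$, such that the part $\Xi$ of this set with
$x_0\in D$ has positive measure, and all branches along orbits in $\Xi$ are
defined on $D$.

Let $O_1$ be a relatively compact open subset of $O$ meeting $J$. By mixing,
the measure of $\{\hat x\in\Xi \mid x_{-n}\in O_1\}$ tends to
$\hat\mu(\Xi)\mu(O_1)>0$. For large $n$ the corresponding branches map $D$
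into $O$, and each branch accounts for measure at most $\delta^{-n}$.
\end{proof}

We call such a ball \emph{good}. Let $D'$ be the concentric ball of half
the radius, and let $S$ be the set of branches on $D$, of positive order,
with image in $D'$. This is a semigroup. Any holomorphic map $D\to D'$ has a
unique fixed point, which attracts all of $D$. The fixed points of the
elements of $S$ are repelling periodic points of $f$. They lie in
$J\cap D'$, and by Lemma \ref{lem:branch} they are dense in it.

\begin{prop} \label{prop:rational}
Let $C\in\GL_{N+1}(\C(X))$, and let $s$ be a meromorphic map from a good
ball $D$ to $\bP^N$. Suppose that
\[
s(z)=C_n(\phi(z))\,s(\phi(z))
\]
for every $n$ and every $\phi\in S$ of order $n$. Then $s$ is the
restriction of a rational map on $X$, which satisfies $s\circ f=Cs$.
\end{prop}

\begin{proof}
We first note that
\begin{equation} \label{eq:germ}
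s\circ f^n=C_ns \ \text{ near } x, \quad\text{if } x\in J\cap D',\
f^n(x)\in D' \text{ and } x,\ldots,f^n(x)\notin Z .
\end{equation}
Indeed, let $\phi$ be the branch sending $f^n(x)$ to $x$, on a connected
neighbourhood $O\subset D'$ of $f^n(x)$ with $\phi(O)\subset D'$. Choose
$\chi\in S$ with image in $O$. The hypothesis for $\chi$ and $\phi\circ\chi$
gives the identity for $\phi$ on $\chi(D)$, hence on $O$.

By \eqref{eq:germ}, the hypothesis persists if we enlarge $Z$ and replace
$D$ by a good ball inside $D'$. Only the projective class of $C$ matters. So
we may assume that $C$ is a matrix of sections of $L^{\otimes m}$,
invertible outside $Z$, that $L$ is trivial near $\overline D$, and that $s$
is given near $\overline D$ by a nowhere vanishing holomorphic vector.

\vspace{2mm}
\underline{A zero estimate}. Let $Q$ be a section of
$L^{\otimes k}\boxtimes\mc{O}(k)$ on $X\times\bP^N$, $k \geq 1$, such that
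$h(z)=Q(z,s(z))$ is not identically zero. We claim that, at the centre
$x_*$ of $D$,
\begin{equation} \label{eq:zero}
\ord_{x_*}h\leq c_0k .
\end{equation}
Here and below the constants $c_i$ are positive and independent of $Q$, $k$
and $n$.

Give $L$ a Fubini--Study metric, with curvature $\omega$. Its pullback by
$f$ differs from its $q$-th power by a bounded factor. Iterating, we get
$(f^n)^*\omega=dd^c\rho_n$ on $D$, with $\rho_n$ smooth, plurisubharmonic
and $|\rho_n|\leq c_1q^n$. Put
\[
h_n(z)=Q\bigl(f^n(z),C_n(z)s(z)\bigr), \qquad
u_n=\log\|h_n\|+k\rho_n+km\sum_{j<n}\rho_j .
\]
Then $u_n$ is plurisubharmonic on $D$, and $dd^cu_n=[\dv h_n]$. Since $C$ is
bounded, $\log\|h_n\|\leq c_2kn+O_Q(1)$.

For a lower bound, fix $\psi\in S$, of order $n_0$ say, and $z_1\in D'$ with
$h(z_1)\neq0$. Let $n=ln_0$ and $z=\psi^l(z_1)$. The first $n$ iterates of
$z$ lie in a compact subset of $X-Z$ depending only on $\psi$. So
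$C_n(z)s(z)$ is a multiple of $s(z_1)$ of norm at least $e^{-c_3n}$, and
$\log\|h_n(z)\|\geq-c_3kn-O_Q(1)$. Thus, for all large multiples $n$ of
$n_0$,
\[
\sup_Du_n\leq c_4kq^n, \qquad \sup_{D'}u_n\geq-c_4kq^n .
\]
These bounds imply that $u_n/(kq^n)$ is bounded in $L^1$ on a ball between
$D'$ and $D$, independently of $Q$. The Chern--Levine--Nirenberg inequality
\cite[Chapter III, \S3]{demailly} gives
\[
\int_{D'}[\dv h_n]\wedge(f^n)^*\omega^{d-1}\leq c_5kq^{nd}=c_5k\delta^n .
\]
On the other hand, if $\phi\in S$ has order $n$, then $h_n\circ\phi$ and $h$
have the same divisor. So the integral over $\phi(D)$ equals
$\int_D[\dv h]\wedge\omega^{d-1}$, which is at least $c_6\ord_{x_*}h$ by
Lelong's inequality. There are at least $c_7\delta^n$ such branches, with
disjoint images. This proves \eqref{eq:zero}.

\vspace{2mm}
\underline{Rationality}. Let $Y\subset X\times\bP^N$ be the Zariski closure
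of the graph of $s$; it is irreducible. By \eqref{eq:zero}, the restrictions
to $Y$ of sections of $L^{\otimes k}\boxtimes\mc{O}(k)$ form a space of
dimension $O(k^d)$. Hence $\dim Y=d$, and the projection $\pi:Y\to X$ is
generically finite, say of degree $a$.

Since $S$ has elements of every large order, $Y$ is preserved by every
large iterate of $(x,y)\mapsto(f(x),C(x)y)$, hence by this map itself. The
induced self map $g$ of $Y$ has the same dynamical degrees as $f$
\cite{dn}, so it has a measure $\nu$ as in (a)--(c). Applying (a) to a
smooth measure on $X$ and to its pullback, we see that $\nu=a^{-1}\pi^*\mu$
over the open set where $\pi$ is a covering.

Suppose $a>1$. Over a small ball in $D'$ meeting $J$, the map $\pi$ has $a$
disjoint sheets. One of them is the graph of $s$, and all have positive
$\nu$-measure. By mixing, a set of positive measure in the graph of $s$ is
sent by some $g^n$ into another sheet. This contradicts \eqref{eq:germ}, so
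$a=1$.
\end{proof}

Each branch of order $n$ lifts to a $G$-equivariant local inverse of $F^n$
on $E$. So $S$ acts on $E|_D$, and on any associated bundle.

\begin{cor} \label{cor:reduction}
Let $G_1\subset G$ be a closed subgroup. If $E/G_1$ has an $S$-invariant
holomorphic section over a good ball, then $G_1=G$.
\end{cor}

\begin{proof}
By Chevalley's theorem, $G_1$ is the stabiliser of a line in a
representation $V$ of $G$. Apply the proposition to the vector bundle
associated to $V$, written in a rational frame. The section extends to an
invariant rational section of the projective bundle. Equivalently, after
enlarging $Z$, we have a $G$-equivariant and $F$-invariant morphism
$E|_{X-Z}\to\bP(V)$. It is constant by Lemma \ref{lem:torsor}, so the line
is fixed by $G$.
\end{proof}

\section{} \label{sec:3}

We now fix $Z$, a good ball $D$ and a holomorphic trivialisation
$E|_D\cong D\times G$. We identify the elements of $S$ with their lifts,
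which have the form
\begin{equation} \label{eq:skew}
w(z,g)=(\phi_w(z),b_w(z)g),
\end{equation}
with $\phi_w:D\to D'$ and $b_w:D\to G$ holomorphic. For any map of this form
we put $\gamma(w)=b_w(p)$, where $p$ is the fixed point of $\phi_w$. If
$w\in S$, then $\gamma(w)^{-1}$ is one of the elements in Theorem
\ref{thm:main}. So it suffices to prove that the Zariski closure $\Omega$ of
$\gamma(S)$ is $G$. We fix a closed embedding of $G$ in some
$\operatorname{SL}_N$.

Call $P\in J\cap D'$ \emph{admissible} if it is a repelling periodic point
whose orbit avoids $Z$. Let $T(z,g)=(\phi(z),b(z)g)$ be the lift of the
branch fixing $P$ whose order is the period of $P$. We shall embed a power
of $T$ in a flow.

Take coordinates centred at $P$, and $\kappa>0$ so small that the germ
$(z,v)\mapsto(\phi(z),\kappa b(z)v)$ of $(\C^{d+N},0)$ has all its
eigenvalues $\lambda_i$ in the open unit disc. By the Poincar\'e--Dulac
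theorem \cite[Chapter I]{iy} this germ equals $\theta^{-1}R\,\theta$, where
$\theta$ is a biholomorphic germ and $R$ is a polynomial map commuting with
the semisimple part $R_s=\operatorname{diag}(\lambda_i)$ of its derivative.
The invertible germs commuting with $R_s$ are polynomials of bounded degree
and form a linear algebraic group. In this group $R=R_s\exp(\eta)$, with
$\eta$ nilpotent.

Choose $m\geq1$ so that the group $\Lambda$ generated by $\kappa^m$ and the
$\lambda_i^m$ is torsion free. Choose a \emph{homomorphism}
$\ell:\Lambda\to\C$ with $e^{\ell(\lambda)}=\lambda$, and write
$\lambda^t=e^{t\ell(\lambda)}$ for $\lambda \in \Lambda$. Since $\ell$
respects the multiplicative relations among the $\lambda_i^m$,
\[
R_t=\operatorname{diag}\bigl((\lambda_i^m)^t\bigr)\exp(tm\eta), \qquad t\in\C,
\]
is a one parameter group, with $R_1=R^m$. An \emph{exponential polynomial}
will mean a finite sum $\sum_{\lambda\in\Lambda}P_\lambda(t)\lambda^t$ with
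$P_\lambda\in\C[t]$. Such a function is zero if it vanishes at all positive
integers.

The Taylor coefficients of $\theta^{-1}R_t\,\theta$ are exponential
polynomials. When $t$ is a positive integer, this germ has the form
\[
(z,v)\mapsto\bigl(\phi_t(z),(\kappa^m)^tb_t(z)v\bigr),
\]
with $b_t$ taking values in $G$. Having this form amounts to the vanishing
of a set of exponential polynomials, so it holds for all $t$. We obtain a
one parameter group of germs $T_t(z,g)=(\phi_t(z),b_t(z)g)$ with $T_1=T^m$.
Let $\xi_P$ be its generator. It is a $G$-invariant vector field, and its
projection $v_P$ to $X$ vanishes at $P$ and has invertible linear part
there, because the eigenvalues of $D\phi(P)$ have modulus less than one.

The coefficients of $R_t$ are linear combinations of finitely many
functions $y_i(t)$, each of the form $t^j\lambda^t$ with $|\lambda|<1$.
These tend to zero as $\operatorname{Re}t\to\infty$ with $\operatorname{Im}t$
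bounded. So we may choose a connected neighbourhood $O_P\subset D'$ of $P$,
on which $\phi$ is a branch with $\phi(O_P)\subset O_P$ and $\xi_P$ is
defined, and a half strip
\[
\Sigma_P=\{t \mid \operatorname{Re}t>\tau_P,\ |\operatorname{Im}t|<1\},
\qquad \tau_P>0,
\]
such that $T_t$ maps $O_P\times G$ injectively into itself for
$t\in\Sigma_P$. Moreover
\begin{equation} \label{eq:param}
\phi_t(z)=\Phi(y(t),z), \qquad b_t(z)=(\kappa^m)^{-t}M(y(t),z),
\end{equation}
where $\Phi(y,z)$ and $M(y,z)$ are holomorphic for $y$ near $0$ and
$z\in O_P$, and $\Phi(0,z)=P$.

A \emph{block} is a map $T_t\circ\chi$, where $P$ is admissible,
$t\in\Sigma_P$, and $\chi\in S$ has image in $O_P$. Such $\chi$ exist by
Lemma \ref{lem:branch}. A block has the form \eqref{eq:skew}, and it belongs
to $S$ if $t$ is an integer. Let $\widehat S$ be the semigroup generated by
$S$ and all blocks.

\begin{lem} \label{lem:interp}
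$\gamma(w)\in\Omega$ for all $w\in\widehat S$.
\end{lem}

\begin{proof}
We use induction on the number of blocks in $w$ whose parameter is not an
integer. Single out one such block, and let its parameter $t$ vary in
$\Sigma_P$, giving maps $w_t$. Let $Q$ be a polynomial in the matrix
entries which vanishes on $\Omega$. The function $Q(\gamma(w_t))$ is
holomorphic on $\Sigma_P$, and by induction it vanishes at the integers in
$\Sigma_P$.

Replace $\phi_t$ by $\Phi(y,\cdot)$ in the composite $\phi_{w_t}$. For $y=0$
the resulting map is constant, so its fixed point is a holomorphic function
of $y$ near $0$. By \eqref{eq:param}, $Q(\gamma(w_t))$ is therefore a finite
sum $\sum_j(\kappa^m)^{-jt}Q_j(y(t))$, with the $Q_j$ holomorphic near $0$.
Expanding in powers of $y$, we get for large $\operatorname{Re}t$ an
absolutely convergent series
\[
Q(\gamma(w_t))=\sum_{\lambda\in\Lambda}P_\lambda(t)\lambda^t .
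\]
The $P_\lambda$ are polynomials, and for each $\epsilon>0$ only finitely
many terms have $|\lambda|\geq\epsilon$.

Suppose some $P_\lambda$ is nonzero, and let $\rho$ be the largest modulus
of such a $\lambda$. For real $t$, the terms of smaller modulus contribute
$O(\rho_1^t)$ for some $\rho_1<\rho$; this follows by truncating the power
series $Q_j$ at a high degree. Hence
$\sum_{|\lambda|=\rho}P_\lambda(n)\lambda^n=O(\rho_1^n)$ for integers
$n\to\infty$. This is impossible, since the $\lambda$ are distinct and of
modulus $\rho$. So the function vanishes for large $\operatorname{Re}t$, and
hence on all of $\Sigma_P$.
\end{proof}

\section{} \label{sec:4}

Let $\mf{g}$ be the Lie algebra of $G$, and let $\At(E)=TE/G$. This is an
algebraic vector bundle on $X-Z$, whose sections are the $G$-invariant
vector fields on $E$, and the derivative of $F$ acts on it. Let $\mc{L}$ be
the span, over the field of meromorphic functions on $D$, of the sections
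\begin{equation} \label{eq:gen}
(\chi\circ w)^*\xi_P ,
\end{equation}
where $P$ is admissible, $\chi\in S$ has image in $O_P$, and $w$ is in
$\widehat S$ or is the identity. Pullback by an element of $\widehat S$ maps
these sections to sections of the same kind, and it preserves rank. Hence
\begin{equation} \label{eq:inv}
w^*\mc{L}=\mc{L} \quad\text{for all } w\in\widehat S .
\end{equation}

\begin{lem} \label{lem:foliation}
Over a dense Zariski open subset of $X$, $\mc{L}$ extends to an
$F$-invariant algebraic subbundle of $\At(E)$. It is closed under brackets,
surjects onto $TX$, and contains $\xi_P$ for every admissible $P$. Its
vertical part is given by an ideal $\mf{h}\subset\mf{g}$ which is normalised
by $G$ and does not depend on the point of $E$.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:inv} and Proposition
\ref{prop:rational}, applied to the Pl\"ucker coordinates of $\mc{L}$. Since
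$\chi^*\xi_P\in\mc{L}$ and $\chi$ is a local inverse of an iterate of $F$,
the field $\xi_P$ lies in $\mc{L}$ on an open subset of $O_P$, and so on
$O_P$.

Applying \eqref{eq:inv} to $\chi$ and to $T_t\circ\chi$ shows that
$T_t^*\mc{L}=\mc{L}$ for $t \in \Sigma_P$. Differentiating in $t$ gives
$[\xi_P,\mc{L}]\subset\mc{L}$. By \eqref{eq:inv} again, all the sections
\eqref{eq:gen} normalise $\mc{L}$. So $\mc{L}$ is closed under brackets.

Let $\alpha$ be a rational $1$-form on $X$ annihilating the image of
$\mc{L}$, and let $P$ be an admissible point at which $\alpha$ is regular.
Differentiating $\alpha(v_P)=0$ at $P$ gives $\alpha(P)\circ Dv_P(P)=0$, so
$\alpha(P)=0$. The admissible points are Zariski dense, hence $\alpha=0$.

Finally, send $e\in E$ to the space of those elements of $\mf{g}$ whose
vertical vector at $e$ lies in $\mc{L}$. Over a dense open subset of $X$
this is an $F$-invariant and $G$-equivariant morphism to a Grassmannian. It
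is constant by Lemma \ref{lem:torsor}.
\end{proof}

Let $H^{\mathrm{an}}$ be the connected Lie subgroup of $G$ with Lie algebra
$\mf{h}$, and let $H$ be its Zariski closure. This is a connected normal
subgroup of $G$.

\begin{lem} \label{lem:H}
$H$ is the identity component $G^0$ of $G$.
\end{lem}

\begin{proof}
Put $\overline G=G/H$ and $\overline E=E/H$. By Lemma \ref{lem:foliation},
the image of $\mc{L}$ in $\At(\overline E)$ is a flat, $F$-invariant
connection $\nabla$ on $\overline E$ over a dense Zariski open set
$U\subset X-Z$. If $P\in U$ is admissible, the image of $\xi_P$ is the
horizontal lift of $v_P$, so it vanishes along $\overline E_P$. Hence
$T_1=T^m$ is the identity on $\overline E_P$, and the monodromy at $P$ has
finite order in $\overline G$.

Let $U_1=U\cap f^{-1}(U)$. Choose a ball $D_1\subset D'$ which is good for
the closed set $X-U_1$, with centre $x_1$ and semigroup $S_1$. Trivialise
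$\overline E$ over $D_1$ by a horizontal section. Each $w\in S_1$ then acts
through a constant $\overline b_w\in\overline G$. The fixed point of $w$ is
admissible, so $\overline b_w$ has finite order. The $\overline b_w$ form a
semigroup of torsion elements, hence a torsion group $\overline G_1$.

Let $\Delta\subset\overline G$ be the group generated by the holonomy of
$\nabla$ along $\pi_1(U,x_1)$ and by one more element: the map
$F:\overline E_{x_1}\to\overline E_{f(x_1)}$, followed by parallel transport
back to $x_1$ along a fixed path. This group is finitely generated. Now $F$
commutes with parallel transport along paths in the connected set $U_1$.
So for any $x\in U_1$ the map $F:\overline E_x\to\overline E_{f(x)}$,
transported to $\overline E_{x_1}$ along any paths in $U$, belongs to
$\Delta$. It follows that $\overline G_1\subset\Delta$.

By Selberg's lemma $\Delta$ has a torsion free subgroup of finite index, so
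$\overline G_1$ is finite. The horizontal section defines an
$S_1$-invariant section of $\overline E/\overline G_1$. By Corollary
\ref{cor:reduction}, $\overline G=\overline G_1$. So $G/H$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.]
Consider a composite $W_t$ of blocks and elements of $S$, in which the
parameters $t=(t_1,\ldots,t_k)$ of the blocks vary independently. The fields
\[
\zeta_i(t)=(DW_t)^{-1}\,\frac{\partial W_t}{\partial t_i}
\]
are holomorphic on $D$, and are of the form \eqref{eq:gen}. Choose $W$ and a
parameter $t^0$ so that the span of the $\zeta_i(t^0)$ over the meromorphic
functions has the largest possible rank. We claim that this span is
$\mc{L}$. Indeed, let $\zeta=(\chi\circ w)^*\xi_P$ be one of the sections
\eqref{eq:gen}. The fields of the longer composite
$T_{t'}\circ\chi\circ w\circ W_t$ at $t=t^0$ include the $\zeta_i(t^0)$ and
$W_{t^0}^*\zeta$. By maximality, $W_{t^0}^*\zeta$ lies in the span of the
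$\zeta_i(t^0)$. The claim now follows from \eqref{eq:inv}.

So there is an open set $O\subset D'$ meeting $J$, over which $\mc{L}$ is a
subbundle as in Lemma \ref{lem:foliation}, spanned at each point by the
$\zeta_i(t^0)$.

The map $w\mapsto b_wG^0$ is a homomorphism from $S$ to the finite group
$G/G^0$. Its image is a subgroup $G_1/G^0$, and the reduction
$D\times G_1$ is $S$-invariant. By Corollary \ref{cor:reduction} the
homomorphism is surjective. Fix a component $G'$ of $G$. Composing an
element of $S$ with image in $O$ with a suitable element of $S$ on the
right, we find $\chi\in S$, with image in $O$, such that the maps
$w_t=\chi\circ W_t$ have $b_{w_t}$ taking values in $G'$. The fields
$\zeta_i$ are the same for $w_t$ as for $W_t$.

Let $z\in O$ be the fixed point of $\phi_{w_{t^0}}$. For $t$ near $t^0$, the
linear map $\C^k\to\mc{L}_z$ given by the $\zeta_i(t)$ is surjective. Since
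$\mc{L}_z$ surjects onto $T_zX$, the map $t\mapsto\phi_{w_t}(z)$ is a
submersion near $t^0$. Thus
\[
\Theta=\{t \mid \phi_{w_t}(z)=z\}
\]
is a manifold near $t^0$, and its tangent space at $t$ is the inverse image
in $\C^k$ of the vertical part of $\mc{L}_z$.

For $t\in\Theta$ put $\beta(t)=b_{w_t}(z)=\gamma(w_t)$. By Lemma
\ref{lem:interp}, $\beta(t)\in\Omega$. Along $\Theta$ we have
$w_t(z,1)=(z,\beta(t))$, so the form $(Dw_t)^{-1}\partial_tw_t$ at $(z,1)$
restricts to $(0,\beta^{-1}d\beta)$. Hence $\beta^{-1}d\beta$ maps each
tangent space of $\Theta$ near $t^0$ onto $\mf{h}$. It follows that $\Omega$
contains a neighbourhood of $\beta(t^0)$ in the coset
$\beta(t^0)H^{\mathrm{an}}$. Being Zariski closed, $\Omega$ contains
$\beta(t^0)H$, which is $G'$ by Lemma \ref{lem:H}. As $G'$ was arbitrary,
$\Omega=G$.
\end{proof}

Apart from (a)--(c), the polarisation was used only in the zero estimate
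\eqref{eq:zero}. This suggests the following, which we leave open.

\begin{ques}
Does Theorem \ref{thm:main} hold for every dominant rational map whose
topological degree exceeds its other dynamical degrees? Does it hold for
H\'enon maps?
\end{ques}

\end{document}
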